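\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Example}[Theorem]{Example}

\DeclareMathOperator{\sdepth}{sdepth}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\pd}{pd}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title{Stanley decompositions and non-partitionable spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct non-partitionable simplicial balls and spheres. Hence
Stanley's conjecture on Stanley decompositions fails for Gorenstein
rings $S/I$, and it does so in every codimension $\geq 31$. For
Cohen-Macaulay rings it fails in every codimension $\geq 5$. We also
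disprove the conjecture for the module $I$, by an ideal of codimension
$3$, which is the least possible value for a Cohen-Macaulay ideal. Both
for Gorenstein rings and for ideals, the depth can exceed the Stanley
depth by an arbitrarily large amount.
\end{abstract}

\section*{Introduction}

This paper is concerned with the range in which Stanley's inequality
between depth and Stanley depth is valid.

Let $S$ be a polynomial ring in $n$ variables over a field $K$, and let
$M=I/J$, where $J\subset I$ are monomial ideals. A {\em Stanley
decomposition} writes $M$ as a finite direct sum of vector spaces
$uK[Z]$, with $u$ a monomial and $Z$ a set of variables. The {\em
Stanley depth} $\sdepth M$ is the largest $d$ for which there is such a
decomposition with $|Z|\geq d$ in every summand. Stanley
\cite[Conjecture 5.1]{St} conjectured that $\sdepth M\geq\depth M$. As
in \cite{HSY}, we call $I$ a {\em Stanley ideal} if this holds for
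$M=S/I$.

Herzog, Soleyman Jahan and Yassemi \cite{HSY} proved that
Cohen-Macaulay monomial ideals of codimension 2 and Gorenstein monomial
ideals of codimension 3 are Stanley ideals. They also showed that the
ideal of a Cohen-Macaulay simplicial complex is a Stanley ideal exactly
when the complex is partitionable. Nagel and R\"omer \cite{NR} extended
the codimension 3 result to 2-Cohen-Macaulay complexes. In the other
direction, Duval, Goeckner, Klivans and Martin \cite{DGKM} found a
non-partitionable Cohen-Macaulay complex. Their smallest example has 16
vertices and codimension 12, and a balanced example was given later in
\cite{JV}.

These complexes are not manifolds, and their face rings are not
Gorenstein. Whether every simplicial ball is partitionable is Question
4.1 of \cite{DGKM}, and to our knowledge the Gorenstein case has
remained open as well. Two other forms of the conjecture also survived,
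namely
\[
\sdepth S/I\geq\depth S/I-1\qquad\text{and}\qquad \sdepth I\geq\depth I.
\]
Katth\"an \cite{Ka1} derived both from a conjecture on Betti posets. A
related inequality, $\sdepth I\geq\sdepth S/I+1$, was proposed by Rauf
\cite{Ra} and Herzog \cite{He}. It has been verified for squarefree
ideals in at most seven variables \cite{KY}.

We show that all these statements are false, over every field. Our main
result, Theorem \ref{gorenstein}, gives a non-partitionable sphere of
codimension 31. So the Gorenstein theorem of \cite{HSY} does not extend
to all codimensions. The same proof yields a non-partitionable ball,
see Example \ref{ball}. By Corollary \ref{gapG}, the difference
$\depth S/I-\sdepth S/I$ can grow linearly with $n$, even for spheres.
For Cohen-Macaulay ideals, Theorem \ref{cm} lowers the codimension of a
counterexample from 12 to 5. In the last section we treat the module
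$I$. Theorem \ref{ideal} gives a Cohen-Macaulay ideal of codimension 3
with $\sdepth I<\depth I$ and $\sdepth I\leq \sdepth S/I$, and Corollary
\ref{gapI} makes the first gap arbitrarily large.

For the module $I$ the codimension 3 is optimal. For $S/I$ we do not
reach the exact thresholds: Cohen-Macaulay ideals of codimension 3 and
4, and Gorenstein ideals of codimension 4 to 30, remain undecided.

All our constructions start from the non-partitionable relative complex
with five facets found in \cite[Remark 3.6]{DGKM}. The idea of letting
many copies of a relative complex compete for a few common faces also
comes from that paper. The gluing theorem used there does not apply to
this small complex, and we replace it by joins and by counting along
slices of a partition. Tensor powers were considered in \cite[Remark
2.5]{Ka1} as a possible way to enlarge the gap, but no upper bound for
their Stanley depth was available. Products of a small poset were used
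for a similar purpose by Matou\v{s}ek \cite{Ma}, in the setting of
LP-type problems.

\section{Stanley decompositions and slices}

Let $S=K[x_v\colon v\in V]$, and write $x_F=\prod_{v\in F}x_v$ for
$F\subseteq V$. For $M=I/J$, with $J\subset I$ squarefree monomial
ideals, put
\[
\cA(M)=\{F\subseteq V\colon x_F\in I\setminus J\}.
\]
Thus $\cA(K[\Delta])=\Delta$ for a simplicial complex $\Delta$. The {\em
interval} $[F,G]$ consists of all $H$ with $F\subseteq H\subseteq G$. We
call $F$ its {\em bottom} and $G$ its {\em top}. An interval is closed
under unions and intersections. By a {\em partition} of a family of sets
we always mean a partition into intervals. By \cite[Theorem 2.1]{HVZ},
and already by \cite{HSY} for $M=S/I$, one has
\begin{equation}\label{sd}
\sdepth M=\max_{\cP}\ \min\{|G|\colon [F,G]\in\cP\},
\end{equation}
where $\cP$ runs through the partitions of $\cA(M)$.

A simplicial complex is {\em partitionable} if it has a partition in
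which every top is a facet. For a Cohen-Macaulay complex $\Delta$,
formula \eqref{sd} says that this happens if and only if $I_\Delta$ is a
Stanley ideal. The {\em codimension} of $\Delta$ is that of $I_\Delta$,
namely $|V|-\dim\Delta-1$. We will often replace all sets by their
complements. This takes partitions to partitions and interchanges tops
and bottoms.

\begin{Lemma}\label{slice}
Let $\cP$ be a partition of a family $\cA$ of subsets of a disjoint
union $V_1\cup V_2$, and let $\tau\subseteq V_2$. Then the intervals
$[F\cap V_1,G\cap V_1]$, for $[F,G]\in\cP$ with $F\cap
V_2\subseteq\tau\subseteq G$, form a partition of $\{\sigma\subseteq
V_1\colon \sigma\cup\tau\in\cA\}$.
\end{Lemma}

\begin{proof}
The set $\sigma\cup\tau$ belongs to $[F,G]$ if and only if $F\cap
V_2\subseteq\tau\subseteq G$ and $\sigma\in[F\cap V_1,G\cap V_1]$.
\end{proof}

We call this partition the {\em slice} of $\cP$ at $\tau$.

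\begin{Corollary}\label{susp}
If $\Delta$ is not partitionable, then neither is its suspension. The
codimension of the suspension is one more than that of $\Delta$.
\end{Corollary}

\begin{proof}
Take the slice at one of the two new vertices. If all tops were facets
of the suspension, then all tops of the slice are facets of $\Delta$.
The suspension has two more vertices and one more dimension.
\end{proof}

Slices also give an upper bound for the Stanley depth of a tensor
power. We write $M^{\otimes k}$ for the tensor product over $K$ of $k$
copies of $M$ in disjoint sets of variables. Then $\cA(M^{\otimes
k})=\cA(M)^k$ and $\depth M^{\otimes k}=k\depth M$. Given a partition,
$G(\sigma)$ denotes the top of the interval containing $\sigma$.

\begin{Proposition}\label{power}
Let $\cT\subseteq\cA(M)$ be nonempty. Suppose that for every partition
of $\cA(M)$ the mean of $|G(\sigma)|$ over $\sigma\in\cT$ is at most
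$\lambda$. Then $\sdepth M^{\otimes k}\leq k\lambda$.
\end{Proposition}

\begin{proof}
Fix a partition of $\cA(M)^k$, and choose
$\sigma=(\sigma_1,\ldots,\sigma_k)$ uniformly at random from $\cT^k$. Let
$G_i(\sigma)$ be the $i$th component of $G(\sigma)$. When the $\sigma_j$
with $j\neq i$ are fixed, $G_i(\sigma)$ is the top of the interval
containing $\sigma_i$ in a slice, and this slice is a partition of
$\cA(M)$. Hence the mean of $|G_i(\sigma)|$ is at most $\lambda$. Summing
over $i$, we find a $\sigma$ with $|G(\sigma)|\leq k\lambda$, and
\eqref{sd} applies.
\end{proof}

\begin{Corollary}\label{join}
Let $\Delta$ be a non-partitionable Cohen-Macaulay complex with $N$
faces, and let $\Delta^{*k}$ be its $k$-fold join. Then
\[
\depth K[\Delta^{*k}]-\sdepth K[\Delta^{*k}]\geq k/N.
\]
\end{Corollary}

\begin{proof}
Let $d=\dim\Delta+1$. In any partition of $\Delta$ all tops have at most
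$d$ elements, and some top has fewer. So Proposition \ref{power} applies
with $\cT=\Delta$ and $\lambda=d-1/N$.
\end{proof}

\section{Cohen-Macaulay monomial ideals of codimension 5}

The goal of this section is the following result.

\begin{Theorem}\label{cm}
There is a non-partitionable simplicial complex of codimension $5$ on
$15$ vertices which is Cohen-Macaulay over every field. For every $c\geq
5$ there is a Cohen-Macaulay monomial ideal of codimension $c$ which is
not a Stanley ideal.
\end{Theorem}

We construct the Alexander dual of the complex. For $k\geq 2$ consider
the following ideals in the $3k$ variables $b_i,p_i,r_i$, where $1\leq
i\leq k$:
\begin{align*}
P_k&=(b_ib_j,\ b_ip_j\colon i\neq j)+(b_1r_1,\ldots,b_kr_k),\\
R_k&=(b_1,\ldots,b_k)(p_jp_l\colon j\neq l)+(b_1p_1r_1,\ldots,b_kp_kr_k).
\end{align*}
Note that $R_k\subset P_k$. We identify a squarefree monomial with its
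support, and ``generator'' means minimal monomial generator.

\begin{Lemma}\label{linear}
The ideal $P_k$ has a $2$-linear resolution, and $R_k$ has a $3$-linear
resolution.
\end{Lemma}

\begin{proof}
It is enough to find linear quotients \cite[Section 8.2]{HH}. The ideals
$(b_ib_j\colon i\neq j)$ and $(b_1,\ldots,b_k)(p_jp_l\colon j\neq l)$ are
matroidal, so they have linear quotients \cite[Section 12.6]{HH}. We list
their generators first, and the remaining generators in any order.

For a remaining generator $b_iv$ of $P_k$, the colon ideal contains all
$b_j$ with $j\neq i$. An earlier generator divisible by none of these
has the form $b_iv'$ and contributes the variable $v'$. For the generator
$b_ip_ir_i$ of $R_k$, the colon ideal is $(p_j\colon j\neq i)$. Indeed,
$b_ip_ip_j$ comes earlier, and every earlier generator is divisible by
some $p_j$ with $j\neq i$.
\end{proof}

Put $W_i=\{b_1,\ldots,b_k,p_i,r_i\}$. The only generator of $R_k$
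contained in $W_i$ is $b_ip_ir_i$.

\begin{Lemma}\label{one}
Consider a partition of $\cA(P_k)$ in which each bottom is a generator
of $P_k$ or of $R_k$. Then at most one of $W_1,\ldots,W_k$ lies in an
interval whose bottom is a generator of $R_k$.
\end{Lemma}

\begin{proof}
Suppose that $W_i$ and $W_j$ both do, with $i\neq j$. Abbreviate
\[
(b,p,r)=(b_i,p_i,r_i),\qquad (a,s,q)=(b_j,p_j,r_j).
\]
In these six variables the generators of $P_k$ are $ab,ap,aq,br,bs$, and
those of $R_k$ are $bpr,asq,aps,bps$. We say that a set {\em belongs to}
the bottom of its interval.

The set $abpr$ lies between $bpr$ and $W_i$, so it belongs to $bpr$. The
set $apr$ can only belong to $ap$. If $abp$ belonged to $ap$ as well,
then so would their union $abpr$. Hence $abp$ belongs to $ab$. For the
same reason $abr$ cannot belong to $ab$, so it belongs to $br$. The set
$bqr$ can only belong to $br$. Therefore $abqr$ belongs to $br$.
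Interchanging $i$ and $j$ shows that $abqr$ belongs to $aq$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cm}]
Take $P=P_2$ and $R=R_2$ in six variables, and $P'=P_3$ and $R'=R_3$ in
nine other variables. The ideal
\[
L=PR'+RP'
\]
is generated by squarefree monomials of degree 5, and $PR'\cap RP'=RR'$.
Tensoring the resolutions from Lemma \ref{linear} gives $\reg PR'=\reg
RP'=5$ and $\reg RR'=6$. The exact sequence
\[
0\to RR'\to PR'\oplus RP'\to L\to 0
\]
now shows that $L$ has a 5-linear resolution. Let $\Delta$ be the complex
whose facets are the complements of the generators of $L$. It has
codimension 5, and it is Cohen-Macaulay by the Eagon--Reiner theorem
\cite{ER}.

Assume that $\Delta$ is partitionable. Taking complements, we obtain a
partition of $\cA(L)$ in which each bottom is a generator of $PR'$ or of
$RP'$. Let $W_1,W_2$ and $W_1',W_2',W_3'$ be the sets of Lemma \ref{one}
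in the two groups of variables, and consider the six sets $W_i\cup W_j'$.

The slice at $W_j'$ is a partition of $\cA(P)$ which satisfies the
hypothesis of Lemma \ref{one}. So for each $j$, at most one set $W_i\cup
W_j'$ belongs to a generator of $RP'$. Likewise, the slice at $W_i$ shows
that for each $i$, at most one set $W_i\cup W_j'$ belongs to a generator
of $PR'$. This gives $6\leq 3+2$, which is absurd.

Higher codimensions are obtained from Corollary \ref{susp}, since
suspensions of Cohen-Macaulay complexes are Cohen-Macaulay.
\end{proof}

\section{Gorenstein monomial ideals of codimension 31}

We come to our main result.

\begin{Theorem}\label{gorenstein}
There is a non-partitionable PL sphere of dimension $39$ on $71$
vertices. For every $c\geq 31$ there is a Gorenstein monomial ideal of
codimension $c$ which is not a Stanley ideal.
\end{Theorem}

The building blocks are the following complexes on $\{1,\ldots,6\}$,
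given by their facets:
\[
X=\langle 2345,\,1234,\,3456,\,1245,\,2356\rangle,\qquad
A=\langle 123,\,125,\,256,\,456\rangle.
\]
Up to relabelling, this is the pair of \cite[Remark 3.6]{DGKM}. It is
also Alexander dual to the pair $P_2,R_2$. The listed orders are
shellings, and the $h$-vectors of $X$ and $A$ are $(1,2,2)$ and $(1,3)$.
Each triangle of $X$ lies in at most two tetrahedra, and each triangle of
$A$ lies in exactly one. Each edge of $A$ lies in at most two triangles
of $A$. We put
\[
Q=X\setminus A,\qquad \Phi=\{145,\,236\}\subset Q,\qquad
\Omega=\{23,\,25,\,45\}\subset A.
\]

\begin{Lemma}\label{local}
Suppose that a family of disjoint intervals, whose tops are facets of
$X$, covers the triangles $145$, $236$, $235$ and $245$. Then it covers
an element of $\Omega$.
\end{Lemma}

\begin{proof}
The triangle $236$ lies only in the facet $2356$, and $145$ lies only in
$1245$. If $235$ is in the interval with top $2356$, then this interval
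contains $235\cap 236=23$. If $245$ is in the interval with top $1245$,
then this interval contains $245\cap 145=45$. Otherwise both $235$ and
$245$ are in the interval with top $2345$, which then contains $25$.
\end{proof}

Let $C=y*A$ be the cone over $A$ with a new apex $y$, and let $E=X\cup
C$. Then $X\cap C=A$, and $E$ is the disjoint union of $C$ and $Q$. In
particular, a face of $E$ which contains an element of $Q$ is itself in
$Q$. We write the faces of the $m$-fold join $E^{*m}$ as
$\sigma=(\sigma_1,\ldots,\sigma_m)$. For $s\geq 0$ define the subcomplex
\[
B(m,s)=\{\sigma\in E^{*m}\colon \sigma_i\in Q\text{ for at most $s$
indices } i\}.
\]

Recall that a simplex is {\em constructible}, and that so is the union of
two constructible $d$-dimensional complexes whose intersection is
constructible of dimension $d-1$. Shellable complexes are constructible,
and so are joins of constructible complexes. We use the following theorem
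\cite[Theorem 11.4]{Bj}: a constructible $d$-dimensional complex is a PL
ball if each of its $(d-1)$-faces lies in at most two facets and some
$(d-1)$-face lies in only one.

\begin{Proposition}\label{isball}
For $m\geq 1$ the complex $B(m,s)$ is a constructible PL ball of
dimension $4m-1$ on $7m$ vertices.
\end{Proposition}

\begin{proof}
We have $B(m,0)=C^{*m}$, and we set $B(0,s)=\{\emptyset\}$. For $m,s\geq
1$ one has
\[
B(m,s)=\bigl(B(m-1,s)*C\bigr)\cup\bigl(B(m-1,s-1)*X\bigr),
\]
and the two parts meet in $B(m-1,s-1)*A$. By induction on $m$, the
complex $B(m,s)$ is constructible of dimension $4m-1$. It contains
$C^{*m}$, and hence all $7m$ vertices.

Each triangle of $E$ lies in at most two tetrahedra. Hence each face of
codimension one of $E^{*m}$, and so of $B(m,s)$, lies in at most two
facets. The triangle $y13$ lies only in the tetrahedron $y123$, so the
face $(y13,y123,\ldots,y123)$ lies in only one facet.
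\end{proof}

It follows that, with a new vertex $z$,
\[
\Sigma(m,s)=B(m,s)\cup\bigl(z*\partial B(m,s)\bigr)
\]
is a PL sphere of dimension $4m-1$ on $7m+1$ vertices. Its codimension is
$3m+1$.

\begin{Proposition}\label{count}
Let $1\leq s\leq m$ and $t=m-s+1$.
\begin{enumerate}
\item[(a)] If $\Sigma(m,s)$ is partitionable, then $3/t+2/s\geq 1$.
\item[(b)] If $B(m,s)$ is partitionable, then $3/t\geq 1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(a) Write $B=B(m,s)$, and fix a partition of $\Sigma(m,s)$ whose tops are
facets. For $\sigma\in B$, let $G_i(\sigma)$ be the part of the top
$G(\sigma)$ in the $i$th copy of $E$. The face
$G(\sigma)\setminus\{z\}$ is either a facet of $B$, or a face of
codimension one which lies in just one facet of $B$. This has three
consequences:
\begin{enumerate}
\item[(i)] $G_i(\sigma)\in Q$ for at most $s$ indices $i$;
\item[(ii)] $G_i(\sigma)$ is a tetrahedron for all $i$, with at most one
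exception;
\item[(iii)] $G_i(\sigma)$ is never $235$ or $245$.
\end{enumerate}
To see (iii), note that each of these triangles is in $Q$ and lies in two
tetrahedra of $X$. Substituting either tetrahedron for the triangle does
not change the number of components in $Q$. So we would get two facets of
$B$ containing $G(\sigma)\setminus\{z\}$.

By a {\em line} we mean an index $i$ together with a tuple
$\tau=(\tau_l)_{l\neq i}$ of elements of $\Phi\cup\Omega$, exactly $s-1$
of which are in $\Phi$. For $\alpha\in X$, let $\tau[\alpha]$ be the tuple
obtained by inserting $\alpha$ in position $i$. It is a face of $B$. We
claim that every line has at least one of the following properties:
\begin{enumerate}
\item[(I)] $G_i(\tau[\omega])$ is a facet of $X$ for some
$\omega\in\Omega$;
\item[(II)] $G_i(\tau[\varphi])=\varphi$ for some $\varphi\in\Phi$.
\end{enumerate}
Indeed, let $\alpha$ be one of $145,236,235,245$. Then
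$G_i(\tau[\alpha])$ contains $\alpha$ and so lies in $Q$. Thus it is
either $\alpha$ or a facet of $X$. If (II) fails, then by (iii) it is a
facet of $X$ for all four triangles. Now apply Lemma \ref{local} to those
intervals of the slice at $\tau$ whose tops are facets of $X$. This gives
(I) and proves the claim.

The number of lines is
\[
N=m\binom{m-1}{s-1}2^{s-1}3^{m-s}.
\]
Let $\cT_j$ be the set of tuples in $(\Phi\cup\Omega)^m$ with exactly $j$
entries in $\Phi$. Then
\[
|\cT_{s-1}|=\binom{m}{s-1}2^{s-1}3^{m-s+1}=\frac{3N}{t},\qquad
|\cT_s|=\binom{m}{s}2^{s}3^{m-s}=\frac{2N}{s}.
\]

To a line with property (I) assign a face
$\sigma=\tau[\omega]\in\cT_{s-1}$ as in (I). For the $s-1$ indices $l$
with $\sigma_l\in\Phi$ we have $G_l(\sigma)\in Q$. By (i), the index $i$
is the only further one with $G_i(\sigma)\in Q$. So $\sigma$ determines
$i$, and hence the line. Thus at most $3N/t$ lines have property (I).

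To a line with property (II) assign a face $\sigma=\tau[\varphi]\in\cT_s$
as in (II). By (ii), the index $i$ is the only one for which
$G_i(\sigma)$ is not a tetrahedron. Again $\sigma$ determines the line,
and at most $2N/s$ lines have property (II). We conclude that $N\leq
3N/t+2N/s$.

(b) The same argument applies to a partition of $B$ whose tops are
facets. Now every $G_i(\sigma)$ is a tetrahedron, so no line has property
(II), and $N\leq 3N/t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gorenstein}]
Take $m=10$ and $s=5$. Then $t=6$ and $3/t+2/s=9/10$. By Proposition
\ref{count}, the sphere $\Sigma(10,5)$ is not partitionable. It has
dimension 39, 71 vertices and codimension 31. By Corollary \ref{susp},
its iterated suspensions are non-partitionable spheres of all larger
codimensions. Finally, the Stanley-Reisner ring of a sphere is Gorenstein
over every field \cite[Section 5.6]{BH}.
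\end{proof}

A join of spheres is a sphere. So Theorem \ref{gorenstein} and Corollary
\ref{join} give the next result.

\begin{Corollary}\label{gapG}
There is an $\varepsilon>0$ such that, for infinitely many $n$, some
Gorenstein squarefree monomial ideal $I$ in $n$ variables satisfies
\[
\sdepth S/I\leq\depth S/I-\varepsilon n.
\]
In particular, the inequality $\sdepth S/I\geq\depth S/I-1$ fails, and so
does every inequality obtained by replacing $1$ with another constant.
\end{Corollary}

\begin{Example}\label{ball}{\em
The complex $B(4,1)$ is a constructible PL ball of dimension 15 on 28
vertices. It consists of the ball $C^{*4}$ and four balls, each
isomorphic to $X*C^{*3}$, attached to its boundary. Here $t=4$, so by
Proposition \ref{count}(b) it is not partitionable. This answers
\cite[Question 4.1]{DGKM} in the negative.}
\end{Example}

\section{The Stanley depth of the ideal itself}

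If $\pd S/I\leq 2$, then $\sdepth I\geq\depth I$, see \cite[Corollary
7.2]{Ka2}. In particular this holds for Cohen-Macaulay monomial ideals of
codimension 2. We show that it fails in the next case.

\begin{Theorem}\label{ideal}
There is a squarefree monomial ideal $I$ in $n$ variables such that $S/I$
is Cohen-Macaulay of codimension $3$ and
\[
\sdepth I\leq n-3=\sdepth S/I,\qquad \depth I=n-2.
\]
\end{Theorem}

We keep the complexes $X$ and $A$ of Section 3, and we denote the
triangles of $A$ by $t_1=123$, $t_2=125$, $t_3=256$, $t_4=456$. Fix a
positive integer $D$. For $g\in\{1,\ldots,D\}^4$ and $v\in\{1,\ldots,6\}$
define a vertex of {\em type} $v$ by
\[
v_g=\bigl(v,\,(g_i)_{i\colon v\notin t_i}\bigr).
\]
Let $V$ be the set of all these vertices, and let $n=|V|$. For
$\sigma\subseteq\{1,\ldots,6\}$ put $\sigma_g=\{v_g\colon v\in\sigma\}$.
Then
\begin{equation}\label{equal}
\sigma_g=\sigma'_h\quad\Longleftrightarrow\quad\sigma=\sigma',\text{ and }
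g_i=h_i\text{ whenever }\sigma\not\subseteq t_i.
\end{equation}
Let $X_g$, $A_g$, $Q_g$ be the copies of $X$, $A$, $Q$ obtained in this
way, and set
\[
\Gamma_0=\bigcup_gA_g,\qquad \Gamma=\bigcup_gX_g,\qquad
\Gamma^+=\Gamma\cup\{F\subseteq V\colon |F|\leq 2\}.
\]
By \eqref{equal}, the set $\Gamma\setminus\Gamma_0$ is the disjoint union
of the $D^4$ sets $Q_g$. On the other hand, each of the 20 faces of $A$,
including the empty one, has at most $D^3$ copies. So $|\Gamma_0|\leq
20D^3$. Our ideal is
\[
I=(x_{V\setminus F}\colon F\in\Gamma^+).
\]

\begin{Lemma}\label{perfect}
The ring $S/I$ is Cohen-Macaulay of codimension $3$.
\end{Lemma}

\begin{proof}
The minimal primes of $I$ correspond to the minimal nonfaces of
$\Gamma^+$, so they have height at least 3. It remains to show that $\pd
I\leq 2$. By Terai's theorem $\pd I=\reg K[\Gamma^+]$, see \cite[Section
8.1]{HH}. So by Hochster's formula we must prove that
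$H_j(\Gamma^+|_W)=0$ for all $j\geq 2$ and all $W\subseteq V$, with
coefficients in $K$. For this purpose we may replace $\Gamma^+$ by
$\Gamma$.

The complexes $X$ and $A$ are shellable, so their $h$-vectors give $\reg
K[X]=2$ and $\reg K[A]=1$. Hence for all $U$ and all $j\geq 2$ we have
$H_j(X|_U)=H_{j-1}(A|_U)=0$, and therefore $H_j(X|_U,A|_U)=0$. It follows
that
\[
H_j(\Gamma|_W,\Gamma_0|_W)=\bigoplus_gH_j(X_g|_W,A_g|_W)=0\qquad\text{for }
j\geq 2.
\]
The triangles $t_1,\ldots,t_4$ have the edges $13,15,26,46$, each of which
lies in no other triangle of $A$. By \eqref{equal}, every triangle of
$\Gamma_0$ then has an edge lying in no other triangle of $\Gamma_0$. So
the 2-dimensional complex $\Gamma_0$ has no nonzero 2-cycle. The long
exact sequence of the pair now gives $H_j(\Gamma|_W)=0$ for $j\geq 2$.
\end{proof}

\begin{Lemma}\label{bottoms}
Fix a partition of $\Gamma^+$, and for a tetrahedron $T$ let $F(T)$ be
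the bottom of the interval containing $T$. Then for at least $D^4-20D^3$
of the indices $g$, the sum of $|F(T)|$ over the five tetrahedra of $X_g$
is at least $11$.
\end{Lemma}

\begin{proof}
Different tetrahedra lie in different intervals, so they have different
bottoms. Hence for all but at most $20D^3$ indices $g$, the five bottoms
lie in $Q_g$. Fix such a $g$ and identify $X_g$ with $X$. Since $Q$
contains neither the empty set nor a vertex, it suffices to show that the
five bottoms are not all edges.

Suppose that they are. The edges in $Q$ are $14,24,34,35,36$. So
$F(1245)$ is $14$ or $24$, and the interval of $1245$ contains $124$. Then
$F(1234)$ is neither $14$ nor $24$, which leaves $F(1234)=34$. In the same
way, the interval of $2356$ contains $356$, and $F(3456)=34$. Two
different intervals thus contain $34$, a contradiction.
\end{proof}

\begin{Lemma}\label{good}
One has $\sdepth S/I=n-3$.
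\end{Lemma}

\begin{proof}
Call a complex on a ground set $U$ {\em $k$-good} if its nonfaces in $U$
have a partition in which all bottoms have at most $k$ elements. A
simplex is 1-good: order $U$, and sort the nonfaces by their first element
outside the simplex. Suppose that the deletion of a vertex $v$ is $k$-good
and its link is $(k-1)$-good, both on $U\setminus\{v\}$. Then the complex
is $k$-good, as one sees by separating the nonfaces which contain $v$ from
the others. Deleting simplicial vertices one at a time, we see that the
clique complex of a chordal graph is 2-good.

Let $\widetilde\Gamma$ be the union of the full simplices on the sets
$\{1,\ldots,6\}_g$. Delete its vertices type by type, in the order
$3,4,1,6,2,5$. Vertices of the same type are never adjacent. By
\eqref{equal}, the link of a vertex at the time of its deletion is as
follows.
\begin{center}
\begin{tabular}{cl}
type & link\\ \hline
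$3$ & the join of an edge with $D$ disjoint triangles\\
$4$ & the join of an edge with $D$ disjoint edges\\
$1$ & a cone over $D$ disjoint star graphs\\
$6$ & a cone over $D$ points\\
$2$ & $D$ points\\
$5$ & $\{\emptyset\}$
\end{tabular}
\end{center}
All of these are clique complexes of chordal graphs. Hence
$\widetilde\Gamma$ is 3-good.

By \eqref{equal}, the set $\widetilde\Gamma\setminus\Gamma$ is a disjoint
union of $D^4$ copies of the family of nonfaces of $X$. This family has
the partition
\[
[16,123456]\cup[135,12345]\cup[246,23456].
\]
So $\Gamma$ is 3-good. The nonfaces of $\Gamma^+$ are the nonfaces of
$\Gamma$ with at least three elements. In an interval $[F,G]$ with
$|F|\leq 3$, sort the sets with at least three elements by their first
$3-|F|$ elements outside $F$. This gives intervals whose bottoms have
exactly three elements. So $\Gamma^+$ is 3-good as well.

The family $\cA(S/I)$ consists of the complements of the nonfaces of
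$\Gamma^+$. Thus \eqref{sd} gives $\sdepth S/I\geq n-3$. Equality holds
because $\dim S/I=n-3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ideal}]
Take any $D\geq 21$. By Lemma \ref{perfect} we have $\depth I=n-2$, and by
Lemma \ref{good} we have $\sdepth S/I=n-3$. The family $\cA(I)$ consists
of the complements of the faces of $\Gamma^+$. By Lemma \ref{bottoms},
every partition of $\Gamma^+$ has a bottom with at least three elements.
So every partition of $\cA(I)$ has a top with at most $n-3$ elements, and
$\sdepth I\leq n-3$ by \eqref{sd}.
\end{proof}

In particular, the inequality $\sdepth I\geq\sdepth S/I+1$ of Rauf and
Herzog fails for this ideal. The gap between depth and Stanley depth can
again be made as large as we wish.

\begin{Corollary}\label{gapI}
For every $k\geq 1$ there is a squarefree monomial ideal $J$ with $\pd
J=2k$ and $\sdepth J\leq\depth J-k/10$.
\end{Corollary}

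\begin{proof}
Take $D=440$. By Lemma \ref{bottoms}, in every partition of $\Gamma^+$ the
mean of $|F(T)|$ over the $5D^4$ tetrahedra is at least
\[
\frac{11}{5}\Bigl(1-\frac{20}{D}\Bigr)=\frac{21}{10}.
\]
So Proposition \ref{power} applies to $M=I$, with $\cT$ the set of
complements of the tetrahedra and $\lambda=n-21/10$. The module
$J=I^{\otimes k}$ is the product of $k$ copies of $I$ in disjoint sets of
variables. It has projective dimension $2k$, depth $k(n-2)$, and Stanley
depth at most $k(n-21/10)$.
\end{proof}

Katth\"an \cite[Conjecture 2.4]{Ka1} conjectured that the Betti poset of
$I$ determines $n-\sdepth S/I$ and $n-\sdepth I$. By \cite[Theorem
3.1]{Ka1}, the first assertion implies $\sdepth S/I\geq\depth S/I-1$, and
the second implies $\sdepth I\geq\depth I$. Corollary \ref{gapG} and
Theorem \ref{ideal} therefore show that both assertions are false.

\end{document}
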